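\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\rD}{\mathrm D}
\newcommand{\sM}{\mathsf M}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{\bf Carleman Estimate for Singular Stochastic Parabolic Equations and Unique Continuation for the $\Phi^4_3$ Dynamics}
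\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove a pathwise Carleman estimate for parabolic equations whose first order coefficients are random distributions, and apply it to two inverse problems for equations driven by space-time white noise. The first is the problem backward in time. We obtain H\"older conditional stability and backward uniqueness for the two-dimensional stochastic Navier--Stokes equations, and for stationary Gaussian drifts of any regularity above $-1/2$. The second is the problem with a local terminal observation, for the dynamical $\Phi^4_3$ model. Two solutions that agree to infinite order at one point, at one time, have the same initial datum. The state at any earlier positive time is a H\"older continuous function of the terminal state on an arbitrarily small ball, uniformly in the initial datum. One null set serves for all initial data.
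\end{abstract}

\noindent{\bf 2020 Mathematics Subject Classification}. 35R30, 60H17, 35B60, 35K58.

\medskip
\noindent{\bf Key Words}. Singular stochastic parabolic equations, Carleman estimate, backward uniqueness, strong unique continuation, conditional stability.

\section{Introduction}

This paper asks how much of the history of a singular stochastic parabolic equation can be read off from its terminal state. The main result, Theorem \ref{thphi}, is that for the $\Phi^4_3$ dynamics the germ of the terminal state at one point determines the whole trajectory. We begin with the notation.

Let $\T^d=\R^d/2\pi\Z^d$, $\rD=-i\nabla$ and $\la k\ra=(1+|k|^2)^{1/2}$. Functions on $\T^d$ are also regarded as periodic functions on $\R^d$. We write $f=\sum_Lf_L$, $L=1,2,4,\dots$, for a smooth Littlewood--Paley decomposition. The spectrum of $f_L$ lies in $\{|k|\le2L\}$, and also in $\{|k|\ge L/2\}$ if $L\ge2$. The H\"older--Besov norm is $\|f\|_{\cC^a}=\sup_LL^a\|f_L\|_{L^\infty}$. A norm without subscript is the $L^2$ norm or the operator norm on $L^2$.

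For a sphere $S\subset\R^d$, of any centre and any radius $R\ge0$, put $p_S(k)=(1+\dist(k,S))^{-1/2}$. For $\delta>0$ define
\begin{equation}\label{bracket}
[f]_\delta=\sup_L\,\sup_S\;L^\delta\,\|p_S(\rD)\,f_L\,p_S(\rD)\|,
\end{equation}
where $f_L$ acts by multiplication on $L^2(\T^d)$. This quantity measures how strongly $f$ couples waves whose frequencies are close to a common sphere. Clearly $[f]_\delta\le\|f\|_{\cC^\delta}$.

Let $t_0<T$, and consider the following equations on $(t_0,T)\times\T^d$, for $w$ with values in $\mathbb C^m$:
\begin{align}
\partial_tw-\Delta w&=\sum_{j=1}^db^j\partial_jw+cw,\label{lin1}\\
\partial_tw-\Delta w&=\Pi\sum_{j=1}^d\partial_j(b^jw).\label{lin2}
\end{align}
Here $b^j(t)$ and $c(t)$ are matrices of distributions, measurable in $t$, and $\Pi$ is a Fourier multiplier which is an orthogonal projection. We assume the following.

\medskip
{\bf (H1)} {\it For some $\beta\in(0,1/2)$, $\delta>0$ and $M>0$, every entry $f$ of every $b^j$ satisfies $\|f(t)\|_{\cC^{-\beta}}+[f(t)]_\delta\le M$ for a.e. $t$.}

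\medskip
{\bf (H2)} {\it For \eqref{lin1}, numbers $\gamma\in(\beta,1-\beta)$ and $\alpha\in(0,1-\gamma)$ are fixed, and $\|c(t)\|_{\cC^{-\alpha}}\le M$ for a.e. $t$. For \eqref{lin2}, a number $\gamma$ with $-\gamma\in(\beta,1-\beta)$ is fixed.}

\begin{definition}
A solution of \eqref{lin1} or \eqref{lin2} is a function $w\in L^2(t_0,T;H^{1+\gamma})$ that satisfies the equation in the sense of distributions.
\end{definition}

By Lemma \ref{product} below, the products are well defined and $\partial_tw\in L^2(t_0,T;H^{\gamma-1})$. Hence $w\in C([t_0,T];H^\gamma)$.

These equations govern differences of solutions of two basic stochastic models. The first is the $\Phi^4_3$ equation
\begin{equation}\label{phi}
\partial_tu=\Delta u-u^3+\infty\cdot u+\xi\quad\text{on }(0,\infty)\times\T^3,\qquad u(0)=u_0,
\end{equation}
where $\xi$ is space-time white noise and the solution is the renormalized one of \cite{Hairer,CC}. Let $X$ and $\Upsilon$ be the stationary solutions of
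\[
(\partial_t-\Delta+1)X=\xi,\qquad(\partial_t-\Delta+1)\Upsilon=\wick{X^2},
\]
where $\wick{X^2}$ is the Wick square. Almost surely, $\wick{X^2}$ and $\Upsilon$ are continuous in time with values in $\cC^{-1-\e}$ and $\cC^{1-\e}$, for every $\e>0$. Fix a small $\kappa>0$. We quote the following facts.

\begin{lemma}[\cite{JP,MW}]\label{known}
Almost surely, the following holds for all $u_0\in\cC^{-1/2-\kappa}$. Equation \eqref{phi} has a global solution, and $u(t)\to u_0$ in distributions as $t\to0$. For $t>0$ one has $u=\Xi+e^{-3\Upsilon}v$, where
\begin{equation}\label{JP}
\partial_tv=\Delta v-6\nabla\Upsilon\cdot\nabla v-e^{-6\Upsilon}v^3+Z_2v^2+Z_1v+Z_0,
\end{equation}
and the random distributions $\Xi,Z_0,Z_1,Z_2$ do not depend on $u_0$. For $0<t_0<T$, $Z_i\in C([t_0,T];\cC^{-2/3})$, and $v$ is bounded in $C([t_0,T];\cC^{4/3})$ independently of $u_0$.
\end{lemma}

The representation is due to Jagannath and Perkowski \cite{JP}. The choice of initial values for $X$ and $\Upsilon$ is immaterial: another choice changes $\Upsilon$ by a more regular function, whose exponential can be absorbed in $v$. Mourrat and Weber \cite{MW} bound $\|u(t)\|_{\cC^{-1/2-\kappa}}$ for $t>0$ independently of $u_0$. The last assertion is their bound combined with the smoothing in the local theory of \eqref{JP}.

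The second model is the Navier--Stokes system
\begin{equation}\label{ns}
\partial_tu=\Delta u-\Pi\dv(u\otimes u)+\Pi\xi\quad\text{on }(0,T]\times\T^2,
\end{equation}
where $\xi$ is vector-valued space-time white noise and $\Pi$ projects onto divergence-free fields of mean zero. Let $\mathcal X$ be the stationary solution of $(\partial_t-\Delta)\mathcal X=\Pi\xi$. Following Da Prato and Debussche \cite{DD}, a solution is a process $u=\mathcal X+v$, continuous on $[0,T]$ as a distribution, with $v\in C((0,T];\cC^{3/4})$, that satisfies \eqref{ns} with $\mathcal X\otimes\mathcal X$ replaced by its Wick product. For existence see \cite{DD,HR}.

Our Carleman estimate reads as follows.

\begin{theorem}\label{thcar}
Assume {\rm(H1)} and {\rm(H2)}. There are constants $W,\tau_0,C\ge1$, depending only on $d,m,M,T-t_0$ and the exponents, with the following property. For $\tau\ge\tau_0$ put
\[
\lambda(t)=\tau e^{2W^2(t-t_0)},\qquad\theta(t)=\exp\int_{t_0}^t\lambda .
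\]
Then every solution of \eqref{lin1} or \eqref{lin2} satisfies
\begin{equation}\label{car}
\int_{t_0}^T\theta^2\|w\|_{H^\gamma}^2\,dt\le C\tau^3\Big(\|w(t_0)\|_{H^\gamma}^2+\theta(T)^2\|w(T)\|_{H^{-1}}^2\Big).
\end{equation}
\end{theorem}

Probability enters only through the next theorem. It shows that $[f]_\delta$ is finite for random fields that are far from being functions.

\begin{theorem}\label{thrandom}
{\rm(i)} Let $0\le\beta_0<1/2$ and $\nu>0$. Let $f(t)$, $t\in[0,T]$, be a centred Gaussian process of distributions on $\T^d$, with time-continuous Fourier coefficients. Suppose that $\E\hat f(t,k)\overline{\hat f(t,k')}=0$ for $k\ne k'$, and that
\[
\E|\hat f(t,k)|^2\le C\la k\ra^{2\beta_0-d},\qquad\E|\hat f(t,k)-\hat f(t',k)|^2\le C|t-t'|^\nu\la k\ra^C.
\]
Then, almost surely, $\sup_{t\le T}(\|f(t)\|_{\cC^{-\beta}}+[f(t)]_\delta)<\infty$ for all $\beta>\beta_0$ and $\delta<1/2-\beta_0$.

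{\rm(ii)} The same conclusion holds, with $\beta_0=0$, for $f=\partial_j\Upsilon$ on $\T^3$.
\end{theorem}

The first inverse problem is this.

\medskip
{\bf The problem backward in time:} {\it For a given realization of the noise, recover the past of a solution from its value at time $T$.}

\begin{theorem}\label{thstab}
Assume {\rm(H1)} and {\rm(H2)}, and let $t_1\in(t_0,T]$. There are $C>0$ and $\vartheta\in(0,1)$, depending only on $t_1-t_0$ and the data listed in Theorem \ref{thcar}, such that every solution of \eqref{lin1} or \eqref{lin2} satisfies
\begin{equation}\label{stab}
\sup_{t_1\le t\le T}\|w(t)\|_{H^\gamma}\le C\|w(t_0)\|_{H^\gamma}^{1-\vartheta}\,\|w(T)\|_{H^{-1}}^{\vartheta}.
\end{equation}
\end{theorem}

By Theorem \ref{thrandom}, this applies almost surely to all Gaussian drifts as in (i), with $\gamma=1/2$ in \eqref{lin1}. The range $\beta<1/2$ is the whole range in which \eqref{lin1} makes sense by Besov product estimates alone. For \eqref{ns} we obtain the following.

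\begin{corollary}\label{corns}
Almost surely, for all $0<t_0<t_1\le T$ and all solutions $u=\mathcal X+v$ and $\tilde u=\mathcal X+\tilde v$ of \eqref{ns}, inequality \eqref{stab} holds for $w=u-\tilde u$ and $\gamma=-1/2$. The constants depend on the noise, on the times and on a bound for $v,\tilde v$ in $C([t_0,T];\cC^{3/4})$. In particular, $u(T)=\tilde u(T)$ implies $u=\tilde u$ on $[0,T]$.
\end{corollary}

The classical theory of backward uniqueness \cite{LM,Gh} treats perturbations that lose at most one derivative, such as bounded drifts. For stochastic equations, Brze\'zniak and Neklyudov \cite{BN} and Barbu and R\"ockner \cite{BR} proved backward uniqueness with multiplicative noise that is regular in space. L\"u \cite{Lu}, whose work is our starting point, used a weight of the same double exponential form as ours to prove H\"older conditional stability with bounded random coefficients and a noise coefficient in $W^{1,\infty}$. The book \cite{LW} describes later developments. None of these results applies to \eqref{phi} or \eqref{ns}, where the drifts $\nabla\Upsilon$ and $\mathcal X$ are not functions. They belong to $\cC^{-\beta}$ for every $\beta>0$, but for systems such a bound is not enough.

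\begin{proposition}\label{counter}
Let $\beta\in(0,1/2)$ and $d=m=2$. There are $T>0$ and $b^1,b^2\in C([0,T];\cC^{-\beta})$ such that \eqref{lin1}, with $c=0$, has a solution $w\in C([0,T];C^\infty)$ with $w(0)\ne0$ and $w(T)=0$.
\end{proposition}

The second inverse problem uses much less data.

\medskip
{\bf The problem with a local terminal observation:} {\it Recover the past of a solution from its value at time $T$ on a small ball.}

\medskip
Solutions of \eqref{phi} are distributions, but by Lemma \ref{known} the difference of two of them is a continuous function at positive times.

\begin{theorem}\label{thphi}
There is an event of probability one on which the following holds for all $T>0$ and $x_0\in\T^3$. Let $u$ and $\tilde u$ be the solutions of \eqref{phi} with any initial data $u_0,\tilde u_0\in\cC^{-1/2-\kappa}$ and the same noise.

{\rm(i)} Suppose that $\|u(T)-\tilde u(T)\|_{L^2(B_\rho(x_0))}=O(\rho^k)$ as $\rho\to0$, for every $k$. Then $u_0=\tilde u_0$.

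{\rm(ii)} For $t_1\in(0,T]$ and $\rho\in(0,1]$ there are $C>0$ and $\vartheta\in(0,1)$, depending only on $t_1,T,\rho$ and the noise, such that
\begin{equation}\label{local}
\sup_{t_1\le t\le T}\|u(t)-\tilde u(t)\|_{L^\infty(\T^3)}\le C\,\|u(T)-\tilde u(T)\|_{L^2(B_\rho(x_0))}^{\vartheta}.
\end{equation}
\end{theorem}

\begin{remark}
No a priori bound is assumed in \eqref{local}. The exceptional set does not depend on $u_0,\tilde u_0,T$ or $x_0$, so these may be chosen as functions of the whole noise path. In particular, the stochastic flow of \eqref{phi} is almost surely injective.
\end{remark}

For deterministic equations with bounded coefficients, results of this kind are due to Poon \cite{Poon} and to Phung and Wang \cite{PW}. A stochastic analogue with local observation was left open in \cite{Lu}, and was obtained by L\"u and Yin \cite{LY} for noise that is regular in space. Moench \cite{Mo} proved unique continuation for eigenfunctions of the Anderson operator in dimension at most two. To our knowledge, even backward uniqueness has not been proved before for \eqref{phi} or \eqref{ns}.

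Several ideas below come from elsewhere. Mallet-Paret and Sell \cite{MS} combined an indefinite quadratic form with bounds for multiplication operators between thin spectral shells, to construct inertial manifolds. Norms built from half a power of the conjugated operator were used for the Calder\'on problem by Haberman and Tataru \cite{HT}, and with a convexified weight by Caro and Rogers \cite{CR}. We estimate Gaussian chaos by flattening tensors, as in \cite{HP,DNY}. The passage to the Hermite operator follows \cite{Poon,KT}, and the choice of a short time window in Section 5 follows \cite{BP}. Proposition \ref{counter} is a simple relative of the examples in \cite{Mi,Me}.

\begin{remark}
We treat periodic boundary conditions only. We do not prove a local result for \eqref{ns}, where the pressure is nonlocal. The KPZ equation corresponds to the endpoint $\beta_0=1/2$ and is not covered.
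\end{remark}

Section 2 contains the proof of Theorem \ref{thcar}, and Section 3 that of Theorem \ref{thrandom}. The backward problem is treated in Section 4, and the local one in Section 5.

\section{Carleman estimate for parabolic equations with distributional coefficients}

We start from an abstract weighted inequality, which will be used for two different operators. Let $A\ge0$ be self-adjoint with compact resolvent, let $(V_a)_{a\in\R}$ be the scale with norms $\|(1+A)^{a/2}\cdot\|$, and let $|\gamma|<1$. Let $\lambda,\mu$ be $C^1$ functions on $[s_0,s_1]$ such that
\begin{equation}\label{lm}
\lambda\ge1,\qquad0<\mu\le\lambda,\qquad\lambda'=2\mu^2,\qquad\frac{|\mu'|}\mu+\frac{\lambda'}\lambda\le\frac\mu2 .
\end{equation}
Put
\[
\theta(s)=\exp\int_{s_0}^s\lambda,\qquad E=\big((A-\lambda)^2+\mu^2\big)^{1/2},\qquad G=(\lambda+A)^\gamma,\qquad\|v\|_\pm=\|E^{1/2}G^{\pm1/2}v\|.
\]

\begin{proposition}\label{abstract}
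Let $U\in L^2(s_0,s_1;V_{1+\gamma})\cap H^1(s_0,s_1;V_{\gamma-1})$ solve $U'+AU=B(s)U$. Suppose that, for a.e. $s$,
\begin{equation}\label{small}
|\la B(s)v,z\ra|\le\tfrac14\|v\|_+\|z\|_-\qquad(v\in V_{1+\gamma},\ z\in V_{1-\gamma}).
\end{equation}
Then
\begin{equation}\label{abs}
\int_{s_0}^{s_1}\theta^2\|U\|_+^2\,ds\le2\|G^{1/2}U\|^2\Big|_{s=s_0}+2\theta^2\|\mathbf 1_{A<\lambda}G^{1/2}U\|^2\Big|_{s=s_1}.
\end{equation}
\end{proposition}

\begin{proof}
Put $J=(A-\lambda)E^{-1}$ and $Q=\theta^2\la JGU,U\ra$. Using $\lambda'=2\mu^2$, we find the identity
\begin{equation}\label{identity}
\frac{Q'}{2\theta^2}=-\Big\la\Big(\frac{(A-\lambda)^2}E+\frac{\mu^4}{E^3}\Big)GU,U\Big\ra+\la\mathcal RGU,U\ra+\operatorname{Re}\la BU,JGU\ra,
\end{equation}
where
\[
\mathcal R=-\frac{(A-\lambda)\mu\mu'}{2E^3}+\frac{\gamma\lambda'J}{2(\lambda+A)}.
\]
It is justified by integrating in $s$ for each eigenvector of $A$ and summing.

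With $q=\mu^2E^{-2}$, the operator in the first bracket is $E(1-q+q^2)\ge\frac34E$. By \eqref{lm}, $|\mathcal R|\le\mu/4\le E/4$. Since $\|JGU\|_-\le\|U\|_+$, the last term in \eqref{identity} is at most $\frac14\|U\|_+^2$. Hence $Q'\le-\frac12\theta^2\|U\|_+^2$. Now integrate, and use $-\mathbf 1_{A<\lambda}\le J\le1$.
\end{proof}

To check \eqref{small}, we only need fine information on the part of the spectrum below $4\lambda$.

\begin{lemma}\label{split}
Suppose that
\begin{align}
|\la Bv,z\ra|&\le\kappa_1\|(\lambda+A)^{\frac{1+\gamma}2}v\|\,\|(\lambda+A)^{\frac{1-\gamma}2}z\|&&\text{for all }v,z,\label{k1}\\
|\la Bv,z\ra|&\le\kappa_2\|E^{1/2}v\|\,\|E^{1/2}z\|&&\text{for }v,z\in\operatorname{Ran}\mathbf 1_{A\le4\lambda}.\label{k2}
\end{align}
Then $|\la Bv,z\ra|\le C_0(\kappa_1\sqrt{\lambda/\mu}+\kappa_2)\|v\|_+\|z\|_-$, with an absolute constant $C_0$. Moreover, \eqref{k1} implies \eqref{k2} with $\kappa_2=5\kappa_1\lambda/\mu$.
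\end{lemma}

\begin{proof}
Split $v$ and $z$ at the spectral value $4\lambda$. Above it, $\lambda+A\le2E$. Below it, $\lambda\le\lambda+A\le5\lambda\le5(\lambda/\mu)E$. Use \eqref{k2} for the term with two low parts, and \eqref{k1} for the other three. The second chain of inequalities also gives the last assertion.
\end{proof}

Bounds of the form \eqref{k1} come from a standard product estimate.

\begin{lemma}\label{product}
Let $0<\alpha<\min(a,a')$, $N\ge1$ and $0<r\le1$. For $f\in\cC^{-\alpha}(\T^d)$ put $\tilde f(y)=f(x_0+ry)$. Then
\[
|\la\tilde fv,z\ra|\le Cr^{-\alpha}N^{\alpha-a-a'}\|f\|_{\cC^{-\alpha}}\|(N^2-\Delta)^{a/2}v\|\,\|(N^2-\Delta)^{a'/2}z\|
\]
on $\R^d$, and also on $\T^d$ if $r=1$.
\end{lemma}

\begin{proof}
Let $\|f\|_{\cC^{-\alpha}}=1$. The sum of the $f_L$ with $L\le N/r$ is bounded by $C(N/r)^\alpha$, which suffices for these terms. For $L\ge2$ the frequencies of $\tilde f_L$ have modulus at least $rL/2$. So, if $P=\mathbf 1_{|\rD|\ge rL/4}$,
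\begin{equation}\label{onehigh}
\la\tilde f_Lv,z\ra=\la\tilde f_LPv,z\ra+\la\tilde f_L(1-P)v,Pz\ra.
\end{equation}
This is at most $CL^\alpha\big((rL)^{-a}N^{-a'}+(rL)^{-a'}N^{-a}\big)$ times the product of the two norms. Sum over $L>N/r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thcar}]
Take $A=-\Delta$ on $\T^d$, $N=\sqrt\lambda$ and $\mu=WN$. Then \eqref{lm} holds if $\tau\ge36W^2$, and $\lambda/\mu\le N$. Until $W$ is fixed, constants do not depend on $W$ or $\tau$.

Consider \eqref{lin1}. Lemma \ref{product}, with $(a,a')=(\gamma,1-\gamma)$, gives \eqref{k1} for $\sum b^j\partial_j$ with $\kappa_1=CN^{\beta-1}$. With $(a,a')=(1+\gamma,1-\gamma)$ it gives \eqref{k1} for $c$ with $\kappa_1=CN^{\alpha-2}$. Hence \eqref{k2} holds for $c$ with $\kappa_2=CN^{\alpha-1}$.

It remains to prove \eqref{k2} for the first order term. Let $S=\{|k|=N\}$ and $p=(W+\dist(\rD,S))^{-1/2}$. Since $p\le W^{-1/2}$ and $p\le p_S(\rD)$, every entry $f$ of $b^j$ satisfies
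\[
\|pfp\|\le M\sum_L\min\big(L^\beta W^{-1},L^{-\delta}\big)\le CW^{-\delta/(\beta+\delta)}.
\]
From $\big||k|^2-N^2\big|\ge N\dist(k,S)$ we get $Np^{-2}\le2E$. On $\operatorname{Ran}\mathbf 1_{A\le4\lambda}$ a derivative costs at most $2N$. Thus \eqref{k2} holds for $\sum b^j\partial_j$ with $\kappa_2=CW^{-\delta/(\beta+\delta)}$.

For \eqref{lin2} we write $\la\Pi\partial_j(b^jv),z\ra=-\la b^jv,\partial_j\Pi z\ra$. The same bounds follow, with $(a,a')=(1+\gamma,-\gamma)$.

By Lemma \ref{split}, the right-hand side of the equation has form bound
\[
C\big(N^{\beta-1/2}+N^{\alpha-1}+W^{-\delta/(\beta+\delta)}\big).
\]
(The middle term is absent for \eqref{lin2}.) Fix $W$, and then $\tau_0$, so that this is at most $1/4$. Then \eqref{abs} holds. Now $E\ge1$ and $\tau\le\lambda\le C\tau$. So $G$ and $(1+A)^\gamma$ differ by a factor of at most $C\tau$, and $\mathbf 1_{A<\lambda}G\le C\tau^2(1+A)^{-1}$. This gives \eqref{car}.
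\end{proof}

We also record a forward estimate. Fix a constant $\lambda$ so large that the right-hand side of the equation satisfies \eqref{k1} with $\kappa_1\le1$. Pairing the equation with $Gw$ gives $\frac d{dt}\|G^{1/2}w\|^2\le2\lambda\|G^{1/2}w\|^2$. Hence
\begin{equation}\label{forward}
\|w(t)\|_{H^\gamma}\le C\|w(t')\|_{H^\gamma}\qquad(t_0\le t'\le t\le T).
\end{equation}

\section{Proof of Theorem \ref{thrandom}}

Let $\|\cdot\|_{S^q}$ be the Schatten norm. We use the noncommutative Khintchine inequality (\cite{LP}; see \cite[Section 9.8]{Pi}). For $2\le q<\infty$, independent standard real Gaussians $g_a$ and finitely many complex matrices $A_a$ of a common size,
\begin{equation}\label{nck}
\Big(\E\Big\|\sum g_aA_a\Big\|_{S^q}^q\Big)^{1/q}\le C_q\Big(\Big\|\Big(\sum A_aA_a^*\Big)^{1/2}\Big\|_{S^q}+\Big\|\Big(\sum A_a^*A_a\Big)^{1/2}\Big\|_{S^q}\Big).
\end{equation}
The two terms on the right are the Schatten norms of the block row and the block column formed by the $A_a$.

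We also need to count lattice points. The part of any sphere that lies in a ball of radius $\varrho$ has area at most $C\varrho^{d-1}$. By the coarea formula, for $\varrho,h\ge1$ such a ball contains at most $Ch\varrho^{d-1}$ lattice points within distance $h$ of $S$. Summing over dyadic $h\le\varrho$, and bounding the remaining terms by $C/\varrho$ each, we obtain
\begin{equation}\label{count}
\sum_{|k-j|\le\varrho}p_S(k)^2\le C\varrho^{d-1}\log(2\varrho)\qquad(j\in\Z^d,\ \varrho\ge1),
\end{equation}
uniformly in $S$.

\medskip\noindent{\bf Step 1. Reduction to finitely many matrices.}
Let $I_L=\Z^d\cap[-3L,3L]^d$, and let $\sM_{L,S}(t)$ be the matrix
\[
\big(p_S(k)\,\hat f_L(t,k-k')\,p_S(k')\big)_{k,k'\in I_L}.
\]
Multiplication by $f_L$ moves frequencies by at most $2L$. Cut $\Z^d$ into cubes of side $L$, and translate each cube to the origin together with the sphere. This gives
\[
\sup_S\|p_S(\rD)f_Lp_S(\rD)\|\le C\sup_S\|\sM_{L,S}\|.
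\]

We claim that there is a family $\mathcal S_L$ of at most $CL^{2d+2}$ spheres such that every $p_S$ is at most $Cp_{S'}$ on $I_L$, for some $S'\in\mathcal S_L$. Write $\dist(k,S)=\big||k-\zeta|-R\big|$. If $|\zeta|\ge L^2$, then
\[
|k-\zeta|=|\zeta|-k\cdot\zeta/|\zeta|+O(1)\qquad(k\in I_L).
\]
So replacing $(\zeta,R)$ by $(L^2\zeta/|\zeta|,\,R-|\zeta|+L^2)$ changes this function by $O(1)$ on $I_L$. We may therefore assume that $|\zeta|\le L^2$ and $R\in\R$. Then $|k-\zeta|\le C_1L^2$ on $I_L$, so moving $R$ to the nearest point of $[0,C_1L^2]$ does not increase the function. Finally, rounding $R$ and the coordinates of $\zeta$ to integers changes it by $O(1)$. This proves the claim. It is thus enough to bound $\max_{S\in\mathcal S_L}\|\sM_{L,S}\|$.

\medskip\noindent{\bf Step 2. A fixed time and a fixed sphere.}
We show that, for all $\e>0$ and $q<\infty$,
\begin{equation}\label{moment}
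\big(\E\|\sM_{L,S}(t)\|^q\big)^{1/q}\le C_{q,\e}L^{\beta_0-1/2+\e},
\end{equation}
uniformly in $t$ and $S$. By H\"older's inequality it suffices to treat large $q$.

In case (i), the matrices $\E\sM\sM^*$ and $\E\sM^*\sM$ are diagonal. By \eqref{count}, their entries are at most
\[
CL^{2\beta_0-d}\sum_{k\in I_L}p_S(k)^2\le CL^{2\beta_0-1}\log(2L).
\]
They have $O(L^d)$ rows, so \eqref{nck} gives \eqref{moment}.

In case (ii), $d=3$ and
\[
f_L(t)=\int_0^\infty m_s(\rD)\wick{X^2}(t-s)\,ds,\qquad|m_s(k)|\le CLe^{-sL^2/4},
\]
where $m_s$ is supported in the $L$-th dyadic region. The integral in $s$ of this bound is $C/L$. By Minkowski's inequality it is therefore enough to prove the following. If $|m|\le1$ and $m$ is supported in that region, then the matrix associated with $m(\rD)\wick{X^2}(t)$ has all moments bounded by $C_{q,\e}L^{1/2+\e}$.

Truncate $X=X(t)$ in frequency. The bounds below do not depend on the truncation and pass to the limit. Let $\tilde X$ be an independent copy of $X$. Then $X'=(X+\tilde X)/\sqrt2$ and $X''=(X-\tilde X)/\sqrt2$ are independent copies of $X$, and $\wick{X^2}=2\E(X'X''\mid X)$. By Jensen's inequality we may replace $\wick{X^2}$ by $X'X''$.

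Expand $X'$ and $X''$ in a real orthonormal basis, and apply \eqref{nck} first in $X'$ and then in $X''$. The result is a sum of the $S^q$ norms of four matrices, obtained by grouping the indices of one tensor into rows and columns. Passing to the complex exponential basis multiplies these matrices by unitaries. In that basis, since $\E|\hat X(k)|^2$ is a constant times $\la k\ra^{-2}$, the tensor is a constant times
\[
h(k,k',k_1,k_2)=p_S(k)\,p_S(k')\,m(k-k')\,\la k_1\ra^{-1}\la k_2\ra^{-1}\,\mathbf 1_{k-k'=k_1+k_2},
\]
with $k,k'\in I_L$. The four groupings are
\[
k\,|\,(k',k_1,k_2),\qquad(k,k_1,k_2)\,|\,k',\qquad(k,k_1)\,|\,(k',k_2),\qquad(k,k_2)\,|\,(k',k_1).
\]

In the first, distinct rows have disjoint supports. In dimension three,
\[
\sum_{k_1+k_2=l}\la k_1\ra^{-2}\la k_2\ra^{-2}\le C\la l\ra^{-1}.
\]
So by \eqref{count} each row has squared norm at most $CL\log(2L)$, and this bounds the squared operator norm. The second grouping is symmetric to the first.

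In the third, an entry vanishes unless $k-k_1=k'+k_2$. The matrix is thus a direct sum of blocks indexed by the common value $j$. Each block has Hilbert--Schmidt norm at most
\[
\sum_{k\in I_L}p_S(k)^2\la k-j\ra^{-2}\le C\log^2(2L).
\]
Here we applied \eqref{count} on each dyadic shell about $j$ of radius at most $L$, and on all of $I_L$ for the terms with $|k-j|>L$. The fourth grouping is the same.

So all four matrices have operator norm at most $CL^{1/2}\log^2(2L)$. They have the same Hilbert--Schmidt norm, which is at most $CL^3$ by the bound on the rows of the first. Since $\|F\|_{S^q}\le\|F\|^{1-2/q}\|F\|_{S^2}^{2/q}$, we obtain \eqref{moment} for large $q$.

\medskip\noindent{\bf Step 3. The suprema.}
We have
\[
\|\sM_{L,S}(t)-\sM_{L,S}(t')\|\le C\sum_{|k|\le2L}|\hat f(t,k)-\hat f(t',k)|.
\]
By hypercontractivity, the $L^q(\Omega)$ norm of this is at most $C_q|t-t'|^{\nu/2}L^{C_2}$, with $C_2$ independent of $q$. In case (ii) this holds with $\nu=2$, by the equation for $\Upsilon$. Take a geometric mean with \eqref{moment}, giving a small weight $\eta$ to the present bound. The increments are then at most $C|t-t'|^{\eta\nu/2}L^{\beta_0-1/2+2\e}$ in $L^q(\Omega)$.

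For $q>2/(\eta\nu)$, Kolmogorov's criterion bounds the supremum over $t$. The maximum over $\mathcal S_L$ costs a factor $CL^{(2d+2)/q}$. So for large $q$,
\[
\Big(\E\sup_{t\le T}\max_{S\in\mathcal S_L}\|\sM_{L,S}(t)\|^q\Big)^{1/q}\le CL^{\beta_0-1/2+3\e}.
\]
Multiplying by $L^\delta$ and summing over dyadic $L$ gives $\sup_t[f(t)]_\delta<\infty$ almost surely.

The bound in $\cC^{-\beta}$ was recalled in Section 1 for case (ii). In case (i), $f_L(t,x)$ has variance at most $CL^{2\beta_0}$. Bernstein's inequality gives $(\E\|f_L(t)\|_{L^\infty}^q)^{1/q}\le C_qL^{\beta_0+d/q}$, and the argument of this step applies again. \qed

\section{Proofs of Theorem \ref{thstab}, Corollary \ref{corns} and Proposition \ref{counter}}

\begin{proof}[Proof of Theorem \ref{thstab}]
Put $a=\|w(t_0)\|_{H^\gamma}$, $b=\|w(T)\|_{H^{-1}}$ and $t'=(t_0+t_1)/2$. On $[t',t_1]$ we have $\theta\ge e^{\tau(t'-t_0)}$, while $\theta(T)\le e^{C\tau}$. By \eqref{forward} and \eqref{car}, there are $c_1,c_2>0$ such that
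\[
\sup_{t_1\le t\le T}\|w(t)\|_{H^\gamma}^2\le C\int_{t'}^{t_1}\|w\|_{H^\gamma}^2dt\le C\big(e^{-c_1\tau}a^2+e^{c_2\tau}b^2\big)\qquad(\tau\ge\tau_0).
\]
If $b=0$, let $\tau\to\infty$. Otherwise $b\le C_1a$ by \eqref{forward}, and we take $\tau=\tau_0+\frac2{c_1+c_2}\log(C_1a/b)$. This gives \eqref{stab} with $\vartheta=c_1/(c_1+c_2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corns}]
The Wick product cancels in the difference, so $w=v-\tilde v$ solves
\[
\partial_tw-\Delta w=-\Pi\dv(u\otimes w+w\otimes\tilde u).
\]
This is \eqref{lin2}, and the entries of $b^j$ are linear combinations of components of $\mathcal X$, $v$ and $\tilde v$. The Fourier coefficients of $\mathcal X$ are stationary Ornstein--Uhlenbeck processes with rate $|k|^2$ and variance $O(|k|^{-2})$. So Theorem \ref{thrandom}(i) applies to $\mathcal X$ with $\beta_0=0$. Also $[v]_{1/3}\le\|v\|_{\cC^{3/4}}$, and likewise for $\tilde v$.

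Thus (H1) holds with $\beta=1/4$ and $\delta=1/3$, on an event that depends only on $\mathcal X$. Since $\cC^{3/4}\subset H^{1/2}$, Theorem \ref{thstab} applies with $\gamma=-1/2$. For the last assertion let $t_0$ and $t_1$ tend to $0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{counter}]
Put $\ell_n=n^{-1-\beta/2}$, $s_n=\sum_{j<n}\ell_j$ and $T=\sum_n\ell_n$. Let $e_n=(e^{inx_1},0)$ for odd $n$, and $e_n=(0,e^{inx_2})$ for even $n$. Let $\phi$ be smooth on $[0,1]$, equal to $0$ near $0$ and to $\pi/2$ near $1$. For $t=s_n+s$ with $0\le s\le\ell_n$, put $\phi_n=\phi(s/\ell_n)$ and
\[
w=a_n\big(e^{-n^2s}\cos\phi_n\,e_n+e^{-(n+1)^2s}\sin\phi_n\,e_{n+1}\big),
\]
where $a_1=1$ and $a_{n+1}=a_ne^{-(n+1)^2\ell_n}$. Then $w$ is smooth for $t<T$, and $a_n\le e^{-(n-1)}$. So $w(t)\to0$ in $C^\infty$ as $t\to T$.

For odd $n$ define
\[
P_nw=\Big(0,\frac{e^{i(n+1)x_2-inx_1}}{in}\,\partial_1w_1\Big),\qquad P_n'w=\Big(\frac{e^{inx_1-i(n+1)x_2}}{i(n+1)}\,\partial_2w_2,\,0\Big).
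\]
For even $n$ exchange the two variables and the two components. Then $P_ne_n=e_{n+1}$, $P_n'e_{n+1}=e_n$ and $P_ne_{n+1}=P_n'e_n=0$. Therefore
\[
\partial_tw-\Delta w=(\partial_s\phi_n)\big(e^{-(2n+1)s}P_n-e^{(2n+1)s}P_n'\big)w.
\]
Since $(2n+1)\ell_n\le3$, each coefficient is one Fourier mode, with frequency of modulus at least $n$ and amplitude at most $Cn^{\beta/2}$. Its norm in $\cC^{-\beta}$ is $O(n^{-\beta/2})$, and it vanishes near $s_n$ and $s_{n+1}$. This proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{thphi}}

We first prove a deterministic statement. Throughout this section $\beta=1/100$, $\gamma=1/4$ and $\alpha=2/3$. Consider the real scalar equation
\begin{equation}\label{grad}
\partial_tw=\Delta w+2\nabla Z\cdot\nabla w+cw\quad\text{on }(t_0,T)\times\T^d,
\end{equation}
and assume that, uniformly in $t$,
\begin{equation}\label{gradhyp}
\|Z\|_{\cC^{1-\beta}}+\|\partial_tZ\|_{\cC^{-1-\beta}}+\max_j[\partial_jZ]_{1/3}+\|c\|_{\cC^{-2/3}}\le M.
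\end{equation}
Then (H1) and (H2) hold, so Theorem \ref{thstab} and \eqref{forward} are available.

\begin{proposition}\label{gauss}
There are $\tau_0$ and $C$, depending only on $d$ and $M$, with the following property. Let $w$ solve \eqref{grad} and have norm at most $1$ in $C([t_0,T];\cC^{4/3})$. Let $x_0\in\T^d$, $0<\ell\le\min(1/2,T-t_0)$, $0<\e\le\ell/8$ and $\tau\ge\tau_0$. Then
\begin{equation}\label{gaussest}
\int_{T-\ell/2}^{T-\ell/4}\|w\|^2dt\le Ce^{d\pi^2/\ell}\Big(2^{-\tau}+\Big(\frac{2\ell}\e\Big)^{6\tau}\int_{\R^d}w(T,x)^2e^{-|x-x_0|^2/4\e}\,dx\Big).
\end{equation}
\end{proposition}

\begin{proof}
Put $N=\sqrt\tau$, and let $K$ be the dyadic number in $(N^{9/10}/2,N^{9/10}]$.

\medskip\noindent{\bf Step 1. Removal of the low frequencies of the drift.}
Let $Z^<=\sum_{L\le K}Z_L$, $Z^>=Z-Z^<$ and $\bar w=e^{Z^<}w$. The function $Z^<$ is bounded uniformly in $K$, so $|\bar w|$ is comparable to $|w|$. A direct computation gives
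\[
\partial_t\bar w=\Delta\bar w+2\nabla Z^>\cdot\nabla\bar w+\bar c\,\bar w,\qquad
\bar c=c+(\partial_t-\Delta)Z^<+\nabla Z^<\cdot(\nabla Z^<-2\nabla Z).
\]
The second term of $\bar c$ is $O(K^{1/3+\beta})$ in $\cC^{-2/3}$. The third is $O(K^{3\beta})$ in $\cC^{-\beta}$, because $\|\nabla Z^<\|_{\cC^{2\beta}}\le CK^{3\beta}$. Thus
\begin{equation}\label{cbar}
\|\bar c\|_{\cC^{-2/3}}\le CK^{1/3+\beta},\qquad\|\bar w\|_{C^1}\le CK^\beta.
\end{equation}

\medskip\noindent{\bf Step 2. Self-similar variables.}
For $t\in[T-\ell,T]$ put
\[
r=\sqrt{T-t+\e},\qquad s=\log\frac{\ell+\e}{r^2},\qquad U(s,y)=r^{d/2}e^{-|y|^2/8}\,\bar w(t,x_0+ry).
\]
Then $s\in[0,s_1]$ with $e^{s_1}\le2\ell/\e$. Also $r\le e^{-s/2}$, and
\begin{equation}\label{normU}
\|U(s)\|^2=\int_{\R^d}\bar w(t,x)^2e^{-|x-x_0|^2/4r^2}dx.
\end{equation}
Let $\cH=-\Delta+|y|^2/16$ and $a_j=\partial_j+y_j/4$. A tilde denotes composition with $y\mapsto x_0+ry$. The equation becomes
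\[
\partial_sU+\cH U=B_1U+B_2U,\qquad B_1=2r\sum_j\widetilde{\partial_jZ^>}\,a_j,\qquad B_2=r^2\,\tilde{\bar c}.
\]
We have $\cH=\sum a_j^*a_j+d/4$ and $\cH a_j=a_j(\cH-\frac12)$. So $a_j$ maps the eigenspace of $\cH$ with eigenvalue $e$ into that with eigenvalue $e-\frac12$, with norm at most $\sqrt e$.

We shall apply Proposition \ref{abstract} with $A=\cH$ and
\[
\mu=\frac N{1+s},\qquad\lambda=\tau\Big(3-\frac2{1+s}\Big)\in[N^2,3N^2].
\]
Condition \eqref{lm} holds for $\tau\ge36$, and $\lambda/\mu\le3(1+s)N$. For this operator $V_{5/4}=\{v\in H^{5/4}:\la y\ra^{5/4}v\in L^2\}$. Since $\bar w$ is bounded in $\cC^{4/3}$, $U$ is bounded in $V_{5/4}$. The estimates of the next step then show that $\partial_sU$ is bounded in $V_{-3/4}$.

\medskip\noindent{\bf Step 3. Bounds that use only regularity.}
By the L\"owner--Heinz inequality, $\|(N^2-\Delta)^{a/2}v\|\le\|(\lambda+\cH)^{a/2}v\|$ for $0\le a\le1$. Also $\|(\lambda+\cH)^{1/8}a_jv\|\le\|(\lambda+\cH)^{5/8}v\|$. Lemma \ref{product}, with $(a,a')=(1/4,3/4)$, therefore gives \eqref{k1} for $B_1$ with
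\begin{equation}\label{k1B1}
\kappa_1=Cr^{1-\beta}N^{\beta-1}.
\end{equation}
For $B_2$ use $a=a'=3/4$, the bound \eqref{cbar} and $\|(\lambda+\cH)^{3/8}v\|\le N^{-1/2}\|(\lambda+\cH)^{5/8}v\|$. This gives \eqref{k1} with $\kappa_1=Cr^{4/3}K^{1/3+\beta}N^{-4/3}$. Since $\frac9{10}(\frac13+\beta)-\frac13<-\frac1{50}$, Lemma \ref{split} shows that
\begin{equation}\label{B2}
|\la B_2v,z\ra|\le C(1+s)r^{4/3}N^{-1/50}\|v\|_+\|z\|_-.
\end{equation}

\medskip\noindent{\bf Step 4. The bound \eqref{k2} for $B_1$.}
Put $Y=N+|\cH-\lambda|$, and $Y_R=N+|\Delta+R^2|$ for $R\ge0$. We first compare $Y$ locally with these constant coefficient operators.

Take $\chi\in C_c^\infty(\R^d)$ such that the translates $\chi_n=\chi(\cdot-n)$, $n\in\Z^d$, satisfy $\sum\chi_n^2=1$. Put $\lambda_n=\lambda-|n|^2/16$ and $R_n=\sqrt{\max(\lambda_n,0)}$. Then
\[
(-\Delta-\lambda_n)\chi_nv=\chi_n(\cH-\lambda)v+\frac{|n|^2-|y|^2}{16}\chi_nv-2\nabla\chi_n\cdot\nabla v-v\Delta\chi_n.
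\]
On the support of $\chi_n$ we have $\big||n|^2-|y|^2\big|\le C\la y\ra$. Moreover,
\[
\|\la y\ra v\|^2+\|\nabla v\|^2\le C\la(1+\cH)v,v\ra\le C\|Yv\|^2,\qquad|\Delta+R_n^2|\le|\Delta+\lambda_n|.
\]
Hence $\sum_n\|Y_{R_n}\chi_nv\|^2\le C\|Yv\|^2$. Interpolating with $\sum_n\|\chi_nv\|^2=\|v\|^2$ gives $\sum_n\|Y_{R_n}^{1/2}\chi_nv\|^2\le C\|Y^{1/2}v\|^2$. So every bounded function $g$ satisfies
\begin{equation}\label{loc}
|\la gv,z\ra|=\Big|\sum_n\la g\chi_nv,\chi_nz\ra\Big|\le C\sup_{R\ge0}\|Y_R^{-1/2}gY_R^{-1/2}\|\;\|Y^{1/2}v\|\,\|Y^{1/2}z\|.
\end{equation}

We apply this to $g=\tilde f_L$, where $f=\partial_jZ$ and $L>K$. The bound in \eqref{bracket} also holds on $L^2(\R^d)$. Indeed, in Fourier variables the operator $p_S(\rD)f_Lp_S(\rD)$ acts separately on each coset $\eta+\Z^d$, where it is the periodic operator for the sphere $S-\eta$. Rescaling, and using $r\le1$, we find that for every sphere $S$
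\begin{equation}\label{scaled}
\|p_S(\rD)\tilde f_Lp_S(\rD)\|\le Mr^{-1}L^{-1/3}\quad\text{on }L^2(\R^d).
\end{equation}

Suppose first that $R\ge rL/8$, and let $S=\{|k|=R\}$. Then
\[
Y_R\ge N+R\dist(\rD,S)\ge\frac{rK}8\,p_S(\rD)^{-2}.
\]
By \eqref{scaled}, $\|Y_R^{-1/2}\tilde f_LY_R^{-1/2}\|\le Cr^{-2}K^{-1}L^{-1/3}$.

Suppose next that $R<rL/8$. Then $Y_R\ge(rL)^2/32$ at frequencies of modulus at least $rL/4$, and $Y_R\ge N$ everywhere. By \eqref{onehigh}, $\|Y_R^{-1/2}\tilde f_LY_R^{-1/2}\|\le CL^\beta N^{-1/2}(rL)^{-1}$.

Now let $v,z\in\operatorname{Ran}\mathbf 1_{\cH\le4\lambda}$. Then $\|Y^{1/2}a_jv\|\le CN\|Y^{1/2}v\|$. Summing \eqref{loc} over $L>K$, we obtain $|\la B_1v,z\ra|\le\Gamma\|Y^{1/2}v\|\,\|Y^{1/2}z\|$ with
\[
\Gamma=C\big(r^{-1}NK^{-4/3}+N^{1/2}K^{\beta-1}\big)\le Cr^{-1}N^{-1/5}.
\]
By \eqref{k1B1} and $Y\ge N$, the same inequality holds with $\Gamma=Cr^{1-\beta}N^\beta$. The geometric mean of these two values, with weights $1/4$ and $3/4$, is at most $Cr^{1/4}N^{-1/25}$. Since $Y\le2(1+s)E$, this proves \eqref{k2} for $B_1$ with
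\begin{equation}\label{k2B1}
\kappa_2=C(1+s)r^{1/4}N^{-1/25}.
\end{equation}

\medskip\noindent{\bf Step 5. Conclusion.}
By \eqref{k1B1}, \eqref{B2}, \eqref{k2B1} and Lemma \ref{split}, the form bound of $B_1+B_2$ is at most $C(1+s)r^{1/4}N^{-1/50}$. Since $r\le e^{-s/2}$, it is at most $1/4$ for all $s$ once $\tau\ge\tau_0$. So \eqref{abs} holds. In it,
\[
e^{\tau s}\le\theta\le e^{3\tau s},\qquad\|U\|_+^2\ge\frac{\tau^{3/4}}{1+s}\|U\|^2,\qquad\mathbf 1_{\cH<\lambda}G\le C\tau^{1/4}.
\]
By \eqref{cbar},
\[
\|G^{1/2}U(0)\|^2\le\tau^{1/4}\|(1+\cH)^{1/2}U(0)\|^2\le C\tau^{1/4}K^{2\beta}\le C\tau^{3/4}.
\]
Therefore
\[
\int_0^{s_1}\frac{e^{2\tau s}}{1+s}\|U\|^2ds\le C\big(1+e^{6\tau s_1}\|U(s_1)\|^2\big).
\]
For $t\in[T-\ell/2,T-\ell/4]$ we have $8/5\le e^s\le9/2$, so $e^{2\tau s}\ge2^\tau$. There also $ds\ge dt$ and $4r^2\ge\ell$. Integrating in \eqref{normU} over the period cell centred at $x_0$ gives $\|w(t)\|^2\le Ce^{d\pi^2/\ell}\|U(s)\|^2$. This proves \eqref{gaussest}.
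\end{proof}

\begin{proof}[Proof of Theorem \ref{thphi}]
We work on the event where Lemma \ref{known} holds and where Theorem \ref{thrandom}(ii) holds for all integer $T$. Fix $0<t_0<T$. By \eqref{JP}, the function $w=v-\tilde v=e^{3\Upsilon}(u-\tilde u)$ solves \eqref{grad} with
\[
Z=-3\Upsilon,\qquad c=-e^{-6\Upsilon}(v^2+v\tilde v+\tilde v^2)+Z_2(v+\tilde v)+Z_1.
\]
Condition \eqref{gradhyp} follows from Lemma \ref{known}, Theorem \ref{thrandom}(ii) and the equation for $\Upsilon$. The constant $M$ and the norm of $w$ in $C([t_0,T];\cC^{4/3})$ are bounded independently of $u_0,\tilde u_0$. Dividing $w$ by such a bound, we may assume that its norm is at most $1$. Since $\Upsilon$ is bounded, it suffices to prove both assertions for $w$.

(i) Split the integral on the right of \eqref{gaussest} at $|x-x_0|=\e^{1/4}$. By hypothesis it is $O(\e^k)$ for every $k$. Fix $\ell$, let $\e\to0$, and then let $\tau\to\infty$. We get $w=0$ on $[T-\ell/2,T-\ell/4]$. Then $w(T)=0$ by \eqref{forward}, and $w=0$ on $(t_0,T]$ by Theorem \ref{thstab}. As $t_0>0$ is arbitrary, $u=\tilde u$ on $(0,T]$. Letting $t\to0$ gives $u_0=\tilde u_0$.

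(ii) Take $t_0=t_1/2$ and put $\eta=\|w(T)\|_{L^2(B_\rho(x_0))}$. The integral on the right of \eqref{gaussest} is at most $\eta^2+Ce^{-\rho^2/8\e}$. Put $a=d\pi^2+1$, and fix $\Lambda\ge8$ so large that
\[
12a\log(2\Lambda)-\rho^2\Lambda/8\le-a.
\]
Choose $\tau=2a/\ell$ and $\e=\ell/\Lambda$, which is allowed for all $\ell$ below some $\ell_0>0$. Then \eqref{gaussest} gives
\[
\int_{T-\ell/2}^{T-\ell/4}\|w\|^2dt\le C\big(e^{-1/\ell}+e^{C_1/\ell}\eta^2\big).
\]
By \eqref{forward} and interpolation with the $H^1$ bound,
\[
\|w(T)\|\le C\|w(t)\|_{H^{1/4}}\le C\|w(t)\|^{3/4}\qquad(t_0\le t\le T).
\]
Hence
\[
\|w(T)\|^{8/3}\le C\ell^{-1}\big(e^{-1/\ell}+e^{C_1/\ell}\eta^2\big)\qquad(0<\ell\le\ell_0).
\]
If $\eta=0$, let $\ell\to0$. If $\eta$ is small and positive, choose $\ell$ so that $e^{-(C_1+1)/\ell}=\eta^2$. If $\eta$ is not small, use the bound on $w$. In every case $\|w(T)\|^{8/3}\le C\eta^{1/(C_1+1)}$.

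Theorem \ref{thstab} now bounds $\sup_{t_1\le t\le T}\|w(t)\|$ by a constant times a positive power of $\eta$. Finally, $\|w\|_{L^\infty}\le C\|w\|^{2/5}\|w\|_{C^1}^{3/5}$ on $\T^3$. This proves \eqref{local}.
\end{proof}

\end{document}
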